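\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\OO}{\mathcal O}
\newcommand{\fO}{\mathfrak O}
\newcommand{\NN}{\mathcal N}
\newcommand{\tL}{\tilde L}
\newcommand{\tM}{\tilde M}
\newcommand{\tW}{\tilde W}
\newcommand{\tX}{\tilde X}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\MW}{MW}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\discr}{discr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\Sh}{Sh}

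\title{Infinitely many elliptic curves over $\Q$ of rank at least $21$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Elliptic curve, Mordell--Weil rank, $K3$-surface,
Coxeter--Todd lattice, Shimura curve}
\subjclass[2020]{Primary: 11G05; Secondary: 14J27, 14J28, 11G18}

\begin{document}

\begin{abstract}
We prove that there is a non-isotrivial elliptic curve of rank at least $20$
over $\Q(s)$ and that infinitely many elliptic curves over $\Q$ have rank at
least $21$. The previous records, set by Elkies in 2006, were $18$ and $19$.
The value $21$ is the largest one allowed by the heuristic of Park, Poonen,
Voight, and Wood. The curves are obtained from elliptic $K3$-surfaces with a
symplectic automorphism of order $3$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper, the ground field has characteristic zero, and elliptic
surfaces are relatively minimal and have a zero section.

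\subsection{Families of large rank}
For which integers $r$ are there infinitely many elliptic curves over $\Q$ of
rank at least $r$? A companion question, related to the first one by
specialization, asks for the largest rank of a non-isotrivial elliptic curve
over $\Q(s)$. Curves of rank at least $12$, $13$, and $14$ over $\Q(s)$ were
found by Mestre~\cite{Mestre}, Nagao~\cite{Nagao}, and Kihara~\cite{Kihara},
respectively. In 2006, Elkies constructed an elliptic $K3$-surface of rank
$17$ over $\Q$. One quadratic base change of this surface gives rank $18$ over
$\Q(s)$, and two give infinitely many curves of rank at least $19$ over $\Q$,
see \cite{Elkies:lectures,Elkies:17}. Individual curves of rank at least $32$
are now known (see~\cite{CLR}), but the two records for families have stood
since then (see \cite[\S1]{Elkies:17}). We improve each of them by $2$.

\begin{theorem}[see \S\ref{proof.20}]\label{th.20}
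There is an elliptic curve
\[
y^2=x^3+A(s)x+B(s),\qquad A,B\in\Q[s],\quad \deg A\le16,\quad \deg B\le24,
\]
with nonconstant $j$-invariant and of rank at least $20$ over $\Q(s)$.
\end{theorem}

\begin{theorem}[see \S\ref{proof.21}]\label{th.21}
There are infinitely many elliptic curves over $\Q$, with pairwise distinct
$j$-invariants, whose rank is at least $21$.
\end{theorem}

Both theorems are unconditional. They are existence statements: we do not
compute the polynomials $A$ and $B$.

\subsection{Comparison with the heuristic}
The model of Park, Poonen, Voight, and Wood~\cite{PPVW} predicts that only
finitely many elliptic curves over $\Q$ have rank greater than $21$. If this
is so, Theorem~\ref{th.21} is sharp. The model also predicts that, for
$1\le r\le20$, there are $H^{(21-r)/24+o(1)}$ curves of rank at least $r$ and
height at most $H$. (The \emph{height} is the minimum of $\max(4|A|^3,27B^2)$
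over the integral equations $y^2=x^3+Ax+B$ of the curve.) For $r=20$, we obtain
the predicted lower bound.

\begin{corollary}[see \S\ref{proof.count}]\label{cor.count}
As $H\to\infty$, the number of elliptic curves over $\Q$ of height at most $H$
and rank at least $20$ is $\gg H^{1/24}$.
\end{corollary}

\subsection{Idea of the proof}
An elliptic $K3$-surface $X$ with a symplectic automorphism $\sigma$ of order
$3$ rotating the base has equation
\[
y^2=x^3+t\,a(t^3)\,x+b(t^3).
\]
The substitution $t=s^2$ turns $X$ into a surface that is also a base change
of a \emph{rational} elliptic surface. Thus, a single quadratic base change
adds a whole lattice $\mathbf E_8$ of sections. A $2$-descent shows that, if
the $\sigma$-invariant sections of $X$ are defined over $\Q$, then a large part
of this lattice can be defined over $\Q$ as well.

We build the Mordell--Weil lattice $W$ of $X$ by gluing a root-free lattice $M$
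of rank $5$ to the Coxeter--Todd lattice. We allow the Galois group to act on
$W$ by a complex reflection, so that only $15$ of the $17$ independent sections
are rational. In return, the moduli space becomes an elliptic curve of positive
rank. Its rational points give us rank $15+5=20$.

One more section appears over a curve of genus one. To show that this curve
has infinitely many rational points, we deform $X$ to a surface of Picard rank
$20$, on which a certain divisor class vanishes.

The general framework is that of Elkies~\cite{Elkies:lectures,Elkies:17}:
root-free lattices, rational points on Shimura curves, and base changes by
rational bisections. The relation between the Coxeter--Todd lattice and
symplectic automorphisms of order $3$ is due to Garbagnati and
Sarti~\cite{GS}. Cyclic base changes and twists were used to obtain large
geometric ranks by, among others, Kuwata~\cite{Kuwata} and
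Kloosterman~\cite{Kloosterman}. Comparing the $2$-descents on a curve and on
its quadratic twist is also a familiar device, cf.~\cite{MR}.

\subsection{Contents of the paper}
In \S\ref{S.lattices}, we construct the lattices. In \S\ref{S.moduli}, they are
realized by $K3$-surfaces defined over $\Q$. Theorem~\ref{th.20} and
Corollary~\ref{cor.count} are proved in \S\ref{S.20}, and Theorem~\ref{th.21}
is proved in \S\ref{S.21}. Apart from one reference to Cremona's tables
in \S\ref{s.Shimura}, all computations can be checked by hand.

\section{Lattices}\label{S.lattices}

Our references for lattices are \cite{Nikulin} and \cite{CS}. For an even
lattice $N$, we denote by $\discr N:=N^\vee\!/N$ its discriminant group,
together with the $\Q/2\Z$-valued quadratic form. A \emph{root} in a positive
definite lattice is a vector of square $2$.

\subsection{The lattices $M\subset\tM$}
Let $\tL$ be the odd lattice with a basis $a_0,\ldots,a_5$ and Gram matrix
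\[
\begin{bmatrix}
1&0&0&0&0&0\\
0&3&1&0&0&1\\
0&1&4&2&2&2\\
0&0&2&5&0&3\\
0&0&2&0&5&0\\
0&1&2&3&0&4
\end{bmatrix},
\]
and let $L\subset\tL$ be spanned by $a_0,\ldots,a_4$. The square of a vector
$\sum x_ia_i$ equals
\begin{equation}\label{eq.norm}
x_0^2+\frac{(3x_1+x_2+x_5)^2}3+\frac{(5x_3+2x_2+3x_5)^2}5
 +\frac{(5x_4+2x_2)^2}5+\beta(x_2,x_5),
\end{equation}
where $\beta(x,y):=(31x^2+14xy+28y^2)/15$. At the pairs $\pm(0,1)$,
$\pm(1,0)$, $\pm(1,-1)$, $\pm(1,1)$, the form $\beta$ takes the values
$\frac{28}{15}$, $\frac{31}{15}$, $3$, $\frac{73}{15}$; at all other nonzero
integral pairs, $\beta>7$. We also see that $\det L=155$ and $\det\tL=273$.

Let $M\subset L$ and $\tM\subset\tL$ be the index $2$ sublattices formed by the
vectors of even square, so that $\det M=620$ and $\det\tM=1092$. The vectors
\begin{gather*}
m_1:=a_0+a_4,\qquad m_2:=a_0+a_3,\qquad m_3:=a_0-a_3,\\
m_4:=a_0+a_1-a_2,\qquad m_5:=a_2-a_3-a_4
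\end{gather*}
have square $6$ and constitute a basis of $M$. We need two more vectors,
\[
m_0:=m_4+a_1+a_3\in M,\qquad n:=2a_5-a_1-a_3\in\tM.
\]
One has $m_0^2=14$, $n^2=8$, and
\begin{gather}
m_1\cdot m_i=-1,\ 1,\ 1,\ -1,\ -3\quad\text{for}\quad i=0,2,3,4,5,
 \label{eq.odd}\\
n\cdot a_i=0,\ -1,\ 1,\ 1,\ 0\quad\text{for}\quad i=0,1,2,3,4.
 \label{eq.n}
\end{gather}

\begin{lemma}\label{lem.M}
Let $m=\sum x_ia_i\in\tL$. Then:
\begin{enumerate}
\item\label{i.M.root} $m^2\ne2$;
\item\label{i.M.rad} if $m\cdot\tL\subset3\Z$, then $m^2\ne6$;
\item\label{i.M.coset} if $m\in m_4+2\tL$ and $m^2-x_0^2\le5$, then
$m=x_0a_0\pm(a_1-a_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $m^2=2$, then $(x_2,x_5)=(0,0)$ or $(0,\pm1)$. In the former case,
$m^2=x_0^2+3x_1^2+5x_3^2+5x_4^2\ne2$. In the latter case,
$m^2\ge\frac13+\frac45+\frac{28}{15}=3$.

(2) The radical of $\tL/3\tL$ is spanned by $r:=a_1-a_2+a_3+a_4+a_5$. If
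$m^2=6$, then $m\notin3\tL$, and we can assume that $m\equiv r\bmod3\tL$. Then
$(x_2,x_5)=(-1,1)$ and $x_1\ne0$. In \eqref{eq.norm}, the second term is at
least $3$, the fourth one is positive, and the last one is $3$. Hence, $m^2>6$.

(3) Here, $x_1,x_2$ are odd and $x_3,x_4,x_5$ are even, so that
$(x_2,x_5)=(\pm1,0)$. The last four terms of \eqref{eq.norm} are at least
$\frac43$, $\frac45$, $\frac45$, $\frac{31}{15}$. These bounds add up to $5$,
and they are attained only if $x_1=-x_2$ and $x_3=x_4=0$.
\end{proof}

\subsection{The lattices $W\subset\tW$}\label{s.W}
Let $\omega:=e^{2\pi i/3}$ and $\theta:=\sqrt{-3}$. The \emph{Coxeter--Todd
lattice} $K$ consists of the vectors of $\Z[\omega]^6$ whose reduction modulo
$2$ is in the hexacode, with the form $x\cdot y=\operatorname{Re}\sum x_i\bar y_i$.
It is even and root free, of rank $12$ and determinant $3^6$, and
$K^\vee=\theta^{-1}K$ (see \cite[Chapter 4, \S9]{CS}). Let
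$e_1,\ldots,e_6\in K$ be the doubles of the standard basis vectors. The form
descends modulo $3$ to $K/\theta K\cong\F_3^6$, and the classes $\bar e_i$ are
an orthonormal basis of this space.

Since $-\det M\equiv1\bmod3$, the space $M/3M$ is anti-isometric to the span of
$\bar e_1,\ldots,\bar e_5$. The space $\tM/3\tM$ is the direct sum of $M/3M$ and
the radical. Hence, there is a homomorphism $\psi\colon\tM\to K/\theta K$ such
that
\[
\psi(\tM)=\psi(M)=\langle\bar e_1,\ldots,\bar e_5\rangle,\qquad
\psi(m)\cdot\psi(m')\equiv-m\cdot m'\bmod3.
\]
By Witt's theorem, we can choose it so that $\psi(n)=\bar e_1$. Define
\[
\tW:=\bigl\{(k,m)\in K\oplus\tM\bigm|\bar k=\psi(m)\bigr\},\qquad
(k,m)\cdot(k',m'):=\tfrac13(k\cdot k'+m\cdot m'),
\]
and let $W\subset\tW$ be the primitive sublattice given by $m\in M$. These are
even lattices, of index $3^6$ in $K\oplus\tM$ and $K\oplus M$, respectively.
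Thus,
\[
\rank W=17,\quad\det W=1860,\qquad\rank\tW=18,\quad\det\tW=1092.
\]
Both lattices have two commuting isometries acting identically on the second
component: $\sigma$ multiplies $k$ by $\omega$, and $\rho$ changes the sign of
the last coordinate of $k$. The invariant lattice $W^\rho$ has rank $15$, and
$W^\sigma\subset W^\rho$ consists of the vectors
\[
\hat m:=(0,3m),\quad m\in M;\qquad\text{one has}\quad
\hat m\cdot\hat m'=3\,m\cdot m'.
\]

\begin{lemma}\label{lem.W}
The lattices $W$ and $\tW$ are root free, and $\sigma$ acts identically on
their discriminant groups. The group $\discr W$ is cyclic; $\rho$ acts by $-1$
on its $3$-part and identically on the other primary parts.
\end{lemma}

\begin{proof}
For a root $(k,m)$ one has $k^2+m^2=6$. Since $K$ and $\tM$ are root free, one
of the components vanishes. If $m=0$, then $k\in\theta K$ and $k^2\ge12$. The
case $k=0$ is excluded by Lemma~\ref{lem.M}(\ref{i.M.rad}).

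A vector $(k,m)$ of either dual lattice has integral products with
$\theta K\oplus0$. Hence, $k\in K$ and
$(\sigma-1)(k,m)\in\theta K\oplus0\subset W$.

Since $W$ is even and of odd rank, the $2$-part of $\discr W$ has odd length;
being of order $4$, it is cyclic. The $3$-part is generated by $(e_6,0)$, which
is a dual vector of square $\frac43$. The other parts come from $M$, as
$K\otimes\Z_p$ is unimodular for $p\ne3$.
\end{proof}

\subsection{Distinguished vectors}\label{s.vectors}
The vectors defined here are used in \S\ref{S.21} only. Pick $m^*\in m_4+2M$
such that $\psi(m^*)=\bar e_1$, and let
\[
v_0:=\hat m_0,\qquad v_1:=(e_1,m^*),\qquad v:=v_0+v_1,\qquad
\tilde v:=(e_1,n).
\]
Then $v_0,v_1\in W^\rho$ and $v_0^2\equiv v_1^2\equiv2\bmod4$, whereas
$\tilde v\in\tW\smallsetminus W$ and $\tilde v^2=4$.

\begin{lemma}\label{lem.v}
These vectors have the following properties:
\begin{enumerate}
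\item\label{i.v.6} the coset $v_1+2\tW$ has no vectors of square $\le6$;
\item\label{i.v.4} $v\equiv\tilde v\bmod2\tW$, and the coset $v+2W$ has no
vectors of square $\le4$;
\item\label{i.v.odd} the product $v_1\cdot\hat m_1$ is odd, and
$\sigma v_1-v_1\notin2W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Such a vector $(k,m)$ would have square $6$, so that $k^2+m^2=18$. Here,
$k\in e_1+2K$ and $m\in m_4+2\tM$; in particular, $m^2\ge6$ and the coordinate
$x_0$ of $m$ is odd.

If $k\ne\pm e_1$, then $(k\pm e_1)^2\ge16$ for both signs. This forces
$k^2=12$, $k\cdot e_1=0$, and $m^2=6$. Hence, $m\cdot n\equiv0\bmod3$. On the
other hand, $m\cdot n=\pm2$ by Lemma~\ref{lem.M}(\ref{i.M.coset})
and~\eqref{eq.n}.

If $k=\pm e_1$, then $m^2=14$ and $\psi(m)=\pm\psi(n)$. By \eqref{eq.n}, both
$x_0=m\cdot a_0$ and $m\cdot a_4$ are divisible by $3$. Thus, $x_0^2=9$, and
Lemma~\ref{lem.M}(\ref{i.M.coset}) gives $m\cdot a_4=\pm2$, again a
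contradiction.

(2) The congruence follows from $m_0+m_4\equiv n\bmod2\tM$, since $\tW$ has odd
index in $K\oplus\tM$. If $v'\in v+2W$, then $v'\pm\tilde v$ are nonzero vectors
of $2\tW$. Adding their squares, we get $2(v')^2+8\ge32$.

(3) One has $v_1\cdot\hat m_1=m^*\cdot m_1\equiv m_4\cdot m_1\bmod2$, and
$(\sigma v_1-v_1)^2=4$.
\end{proof}

\subsection{The transcendental lattice}\label{s.T}
Let $\BB$ be the indefinite quaternion algebra over $\Q$ of discriminant
$930=2\cdot3\cdot5\cdot31$. Fix a maximal order $\fO\subset\BB$, denote by
$\fO^\sharp$ its dual with respect to the reduced trace, and let
\[
T:=\{x\in\fO^\sharp\mid\trd x=0\},\qquad x\cdot y:=930\trd(xy).
\]
This lattice has signature $(2,1)$, and $T_p:=T\otimes\Z_p$ is unimodular for
$p\nmid930$. For $p\mid930$, write $\fO_p=R_p\oplus R_p\pi$, where $R_p$ is the
unramified quadratic extension of $\Z_p$, $\pi^2=p$, and $\pi r=\bar r\pi$ for
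$r\in R_p$. Then we have an orthogonal decomposition
\begin{equation}\label{eq.Tp}
T_p=\Z_p\epsilon\oplus R_p\pi^{-1},\qquad \epsilon\cdot\epsilon=1860\,u_p,
\end{equation}
where $\epsilon=\sqrt{u_p}\in R_p$, with $u_2=-3$ and $u_p$ a nonresidue for odd
$p$. The second summand is even and unimodular. Thus, $T$ is even and
$\discr T$ is cyclic of order $1860$, its $p$-part being generated by
$\epsilon/2p$.

\begin{lemma}\label{lem.discr}
One has $\discr T\cong\discr W$.
\end{lemma}

\begin{proof}
For $p=3,5,31$, the $p$-part of either form is determined by the Legendre
symbol of $1860\,(y\cdot y)$, where $y$ is a $p$-adic dual vector representing
a generator. For $T$, this symbol is $-1$ by \eqref{eq.Tp}. For $W$ and $p=3$,
take $y=(e_6,0)$; this gives $2480\equiv2\bmod3$. For $p=5$ or $31$, take
$y=(0,a_4^*)$, where $a_4^*\in L^\vee$ is the last vector of the dual basis. Its
square in $L^\vee$ is $43/155$, and we get $172$, a nonresidue modulo both $5$
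and $31$.

The nondegenerate quadratic forms on $\Z/4$ take value $u/4$, $u=1,3,5,7$, on a
generator, and they are distinguished by their signature $u\bmod8$. The
signatures $17$ and $1$ of $W$ and $T$ agree modulo $8$. By Milgram's formula,
the $2$-parts are also isomorphic.
\end{proof}

\begin{lemma}\label{lem.OT}
The isometries of $T$ are the maps $x\mapsto\pm gxg^{-1}$, where
$g\in\BB^\times$ normalizes $\fO$. For $p\mid930$, conjugation by $g$ acts on
the $p$-part of $\discr T$ by $(-1)^e$, where $e$ is the $p$-adic valuation of
the reduced norm of $g$.
\end{lemma}

\begin{proof}
Any isometry of $T\otimes\Q$ is, up to sign, a conjugation. The lattice
$930\,T^\vee$ is the image of $\fO$ under $x\mapsto x-\frac12\trd x$, and $\fO$
is the set of integral elements of $\BB$ mapped to this lattice. Hence, a
conjugation preserves $T$ if and only if it preserves $\fO$.

Locally, $g$ is a unit times a power of $\pi$, and
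$\pi\epsilon\pi^{-1}=-\epsilon$. A unit acts identically on the field
$\fO_p/\pi\fO_p$. Since $\epsilon\in\Z_p+2\fO_p$, it changes $\epsilon$ by a
traceless element of $2\pi\fO_p$, that is, by an element of $2pT_p$.
\end{proof}

\section{The $K3$-surfaces}\label{S.moduli}

The goal of this section is Theorem~\ref{th.K3}. The standard facts on
$K3$-surfaces, including the global Torelli theorem and the surjectivity of the
period map, can be found in~\cite{Huybrechts}.

\subsection{Elliptic surfaces (see \cite{Shioda})}\label{s.elliptic}
Let $X\to\PP^1$ be an elliptic surface over an algebraically closed field, with
zero section $O$ and $\chi:=\chi(\OO_X)>0$. We write $(D.D')$ for intersection
numbers. If all fibers are irreducible, the group of sections $\MW(X)$ is a
torsion free even lattice, and the height of a section $P\ne O$ is
\begin{equation}\label{eq.height}
P^2=2\chi+2(P.O).
\end{equation}
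If, in addition, $\chi=1$, then $\MW(X)\cong\mathbf E_8$. A base change of
degree $d$ multiplies heights by $d$.

Let $U$ be the lattice with a basis $f,o$ such that $f^2=0$, $f\cdot o=1$,
$o^2=-2$. Suppose that $X$ is a $K3$-surface and $\NS(X)\cong U\oplus N(-1)$,
where $N$ is root free. Changing the isomorphism by a sign and by reflections,
we can, and always do, assume that $f$ is nef. Then $f$ and $o$ are the classes
of a fiber and a section of an elliptic fibration with irreducible fibers, the
class $3f+o$ is ample, and $\MW(X)=N$. The section corresponding to $w\in N$ has
class $o+\frac12w^2f+w$. (Squares of vectors of $N$ always refer to the
positive definite form.) The component in $N$ of a divisor class is called its
\emph{trace}; it is the sum of the points of the divisor on the generic fiber.

\subsection{The Shimura curve}\label{s.Shimura}
Let $\Sh$ be the canonical model over $\Q$ of the Shimura curve of $\fO$, and let
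$w_d$, $d\mid930$, be its Atkin--Lehner involutions. They are defined over $\Q$,
and we put
\[
\Lambda:=\Sh/\{1,w_3,w_{310},w_{930}\}.
\]
We use the following facts, which are collected in \cite[Appendix]{GR}.
\begin{enumerate}
\item[(S1)] The number of points of $\Sh$ with complex multiplication (CM) by
the maximal order of discriminant $\Delta<0$ is
$h(\Delta)\prod_{p\mid930}\bigl(1-(\frac\Delta p)\bigr)$. For $d>2$, the fixed
points of $w_d$ are the points with CM by the orders containing $\sqrt{-d}$.
\item[(S2)] A point with CM by an order generates, over the corresponding
quadratic field, the ring class field of this order. If the order is maximal,
of class number one, and all primes $p\mid930$ are inert, then the image of the
point in $\Sh/w_{930}$ is rational.
\item[(S3)] (Ribet's isogeny theorem.) The Jacobian of $\Sh$ is isogenous over
$\Q$ to the new part of $J_0(930)$, so that each $w_p$ corresponds to minus the
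classical involution $w_p$.
\end{enumerate}

\begin{proposition}\label{prop.Lambda}
The curve $\Lambda$ has genus one. It has at least eight rational points with CM
of discriminant $-67$ or $-163$, and infinitely many rational points without CM.
\end{proposition}

\begin{proof}
Since $5$ splits in $\Q(i)$ and $31$ splits in $\Q(\omega)$, the curve $\Sh$ has
no elliptic points, and its genus is $1+\varphi(930)/12=21$. Counting reduced
forms, one finds $h(-1240)=8$ and $h(-3720)=24$. By (S1), the involutions $w_3$,
$w_{310}$, $w_{930}$ have $0$, $16$, $24$ fixed points, respectively. The Hurwitz
formula $40=4(2g-2)+40$ gives $g(\Lambda)=1$.

The primes $2,3,5,31$ are inert in $\Q(\sqrt{-67})$ and $\Q(\sqrt{-163})$. Each of
the two maximal orders contributes $16$ points of $\Sh$ and, by (S2), at least
four rational points of $\Lambda$.

Thus, $\Lambda$ is an elliptic curve over $\Q$. By (S3), its conductor is $930$
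and its newform is fixed by the Fricke involution, as $930$ has four prime
factors. Hence, its root number is $-1$. According to Cremona's
tables~\cite{Cremona}, every elliptic curve of conductor $930$ with root number
$-1$ has rank one. Therefore, $\Lambda(\Q)$ is infinite. By (S2), a rational CM
point of $\Lambda$ comes from an order of class number at most $4$, and there
are finitely many such points.
\end{proof}

A systematic study of the Atkin--Lehner quotients of small genus is found
in~\cite{PS}.

\subsection{Marked surfaces}\label{s.marked}
Let $S:=U\oplus W(-1)$, and extend $\sigma$ and $\rho$ to $S$ identically on $U$.
A \emph{marked surface} is a complex $K3$-surface $X$ with a primitive isometric
embedding $\mu\colon S\to\NS(X)$. Two marked surfaces $(X,\mu)$, $(X',\mu')$ are
\emph{equivalent} if a Hodge isometry $H^2(X;\Z)\to H^2(X';\Z)$ takes $\mu$ to
$\mu'$ or $\mu'\rho$.

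By Lemma~\ref{lem.discr}, the lattices $S$ and $T$ glue to the $K3$-lattice.
Since $\discr S$ is cyclic, the primitive embedding of $S$ to the $K3$-lattice is
unique up to isometries of the latter \cite[Theorem 1.14.4]{Nikulin}. Hence, the
equivalence classes are the orbits, on the period domain of $T$, of the group of
those isometries of $T$ that act on $\discr T\cong\discr W$ as $1$ or $\rho$. By
Lemmas \ref{lem.W} and~\ref{lem.OT}, this group consists of the conjugations by
the elements of the normalizer of norm $\pm1$, $\pm3$ and the negatives of the
conjugations by those of norm $\pm930$, $\pm310$. The period domain is the union
of the two half-planes, and $\fO$ has units of norm $-1$. We conclude that
\emph{the set of equivalence classes of marked surfaces is $\Lambda(\C)$}. One
has $\NS(X)=\mu(S)$ unless the corresponding point has CM.

Call a point of $\Lambda(\C)$ \emph{ample} if it has a representative $(X,\mu)$
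such that $\mu(S)$ contains an ample class. This is the case if and only if no
$(-2)$-class in $\NS(X)$ is orthogonal to $\mu(S)$. Such a representative is a
member of a smooth projective family of marked surfaces over a smooth connected
complex algebraic curve $V$, with a nonconstant period map
$p\colon V\to\Lambda_\C$. Indeed, the moduli stack of lattice polarized
$K3$-surfaces is algebraic and smooth of dimension $20-\rank S=1$ (see
\cite[Proposition 1.4 and \S2]{Beauville}), and the local Torelli theorem
applies. The map $p$ is algebraic by Borel's theorem~\cite{Borel}. In particular,
its image is cofinite.

The group $\Aut\C$ acts on marked surfaces by conjugation. This action respects
the equivalence, since a Hodge isometry is a composition of $\pm1$, reflections
in $(-2)$-classes, and an isomorphism of surfaces. We need to know that it agrees
with the $\Q$-structure of $\Lambda$.

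\begin{lemma}\label{lem.Galois}
If $(X,\mu)$ represents an ample point $\lambda$, then, for any $\tau\in\Aut\C$,
the conjugate surface $(X,\mu)^\tau$ represents $\tau(\lambda)$.
\end{lemma}

\begin{proof}
Let $\tau_*$ be the permutation of $\Lambda(\C)$ given by the conjugation of
surfaces, and let $\alpha:=\tau^{-1}\circ\tau_*$. Consider a family over $V$ as
above, and let $p'$ be the period map of the conjugate family. Then
$\alpha\circ p=\tau^{-1}\circ p'\circ\tau$ is a morphism $V\to\Lambda_\C$. Since
$p$ is an open map, the restriction of $\alpha$ to $p(V)$ is continuous; besides,
it is injective and has a constructible graph. It follows that, on the set of
ample points, $\alpha$ coincides with an automorphism of $\Lambda_\C$. A
nontrivial automorphism of a curve of genus one has at most four fixed points.
Thus, it suffices to show that the eight CM points in
Proposition~\ref{prop.Lambda} are ample and fixed by $\tau_*$.

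Let $(X,\mu)$ represent one of them. The transcendental lattice of $X$ is
$T\cap y^\perp$, where $y=\sqrt{-d}\in\fO$ and $d=67$ or $163$. At a prime
$p\mid930$, this lattice is the unimodular summand in \eqref{eq.Tp}. At the other
primes, $T_p$ is unimodular and $y\cdot y=-1860d$. Hence, the determinant is $d$.
As $d\nmid2\det S$, there is no $(-2)$-class orthogonal to $\mu(S)$, and the point
is ample.

The transcendental lattice of $X^\tau$ also has determinant $d$. Since $h(-d)=1$,
the two transcendental lattices are Hodge isometric. Their discriminant forms
have prime order and, hence, no automorphisms other than $\pm1$. After a change
of sign if necessary, this Hodge isometry glues with the natural isometry
$\NS(X)\to\NS(X^\tau)$. Thus, $(X,\mu)^\tau$ is equivalent to $(X,\mu)$.
\end{proof}

\subsection{The descent}

\begin{theorem}\label{th.K3}
Each point $\lambda\in\Lambda(\Q)$ without CM is represented by an elliptic
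$K3$-surface $X\to\Pi\cong\PP^1_\Q$ defined over $\Q$ and such that:
\begin{enumerate}
\item the fibers are geometrically irreducible and the $j$-invariant is
nonconstant;
\item $\MW(X_{\bar\Q})=W$, and all sections in $W^\rho$ are defined over $\Q$;
\item $\sigma$ is induced by a symplectic automorphism of $X$ of order $3$,
defined over $\Q$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a representative $(X,\mu)$ as in \S\ref{s.elliptic}. Its transcendental
lattice $T$ has odd rank, so that its only Hodge isometries are $\pm1$. The maps
$1$, $-1$, and $\rho$ are pairwise distinct on $\discr S$. Hence, an automorphism
of $X$ acting on $S$ as $1$ or $\rho$ is trivial on $H^2(X;\Z)$, and it is the
identity.

By Lemma~\ref{lem.Galois}, the pair $(X,\mu)$ is equivalent to all its
conjugates. The equivalences preserve the ample class $3f+o$, and they are
induced by isomorphisms. Thus, the projective surface $X$ with the extra
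structure $\{\mu,\mu\rho\}$ is isomorphic to each of its conjugates in a unique
way. By Weil's descent theorem~\cite{Weil}, it has a model over $\Q$ such that
$\Gal(\bar\Q/\Q)$ acts on $S$ through $\{1,\rho\}$. The fibration and the sections
in $W^\rho$ are then defined over $\Q$. The base $\Pi\cong O$ has genus zero, and
it carries a divisor of odd degree $(\hat m_1.O)=7$, see \eqref{eq.height}.
Hence, $\Pi\cong\PP^1_\Q$.

By Lemma~\ref{lem.W}, the isometry $\sigma$ extends to $H^2(X;\Z)$ identically on
$T$. It fixes an ample class, so it is induced by a symplectic automorphism. Since
$\sigma$ commutes with $\rho$, all Galois conjugates of this automorphism act on
$S$ in the same way; therefore, they coincide.

If $j$ were constant, all singular fibers would be cuspidal and $j=0$. Then $X$
would have an automorphism multiplying the holomorphic $2$-form by $\omega$,
whereas automorphisms act on $T$ by $\pm1$.
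\end{proof}

\section{Proof of Theorem~\ref{th.20}}\label{S.20}

\subsection{The quadratic base change}\label{s.twist}
In this subsection, the ground field $\Bbbk$ is $\bar\Q$ or $\C$, and $X$ is any
elliptic $K3$-surface with irreducible fibers and a symplectic automorphism
$\sigma$ of order $3$ preserving $f$ and $o$.

The action of $\sigma$ on the base is nontrivial, since a nontrivial automorphism
of the generic fiber fixing the origin cannot preserve the invariant
differential. In appropriate Weierstrass coordinates,
$\sigma(x,y,t)=(\zeta^2x,\zeta^3y,\omega t)$, and the invariance of
$dx\wedge dt/y$ gives $\zeta=\omega$. Hence, the equation has the form
\[
X\colon\quad y^2=x^3+t\,a(t^3)\,x+b(t^3),\qquad\deg a\le2,\quad\deg b\le4.
\]
The fibers over $0$ and $\infty$ are irreducible. This implies that $b(0)\ne0$ and
$\deg b=4$; in particular, both fibers are smooth.

Let $Z$ be the base change of $X$ by $t=s^2$. It has irreducible fibers and
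$\chi=4$. Denote by $\iota$ the deck involution of $Z\to X$, and lift $\sigma$ to
an automorphism of $Z$ of order $3$. Let $u:=t^3=s^6$ and consider the two
elliptic surfaces
\begin{alignat*}2
Y&\colon\quad& y^2&=x^3+u^3a(u)\,x+u^4b(u),\\
R&\colon\quad& y^2&=x^3+u\,a(u)\,x+u\,b(u).
\end{alignat*}
They differ by the quadratic twist by $u$, and both pull back to $Z$. Under these
identifications, $\MW(Y)=\MW(X)^\sigma$ and
\[
E:=\MW(R)=\{Q\in\MW(Z)\mid\sigma Q=Q,\ \iota Q=-Q\}.
\]
Over $u=0$ and $\infty$, the fibers of $Y$ are of type $\mathrm{IV}^*$ and those of
$R$ are of type $\mathrm{II}$. All other fibers of both surfaces are irreducible.
The surface $R$ is rational, so that $E\cong\mathbf E_8$.

For $P\in\MW(X)$ and $Q\in E$, we write $P^2$ and $Q^2$ for the heights on $X$ and
$R$, respectively. The height of $P+Q$ on $Z$ is then $2P^2+6Q^2$.

\begin{lemma}\label{lem.descent}
For each $P\in\MW(X)^\sigma$ there is $Q\in E$, unique modulo $2E$, such that
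$P+Q\in2\MW(Z)$. The resulting homomorphism
\[
\MW(X)^\sigma/2\MW(X)^\sigma\to E/2E
\]
is injective, and it preserves squares modulo $4$ and products modulo $2$.
\end{lemma}

\begin{proof}
Regard $Y$ and $R$ as elliptic curves over $F:=\Bbbk(u)$. All component groups of
$Y$ have odd order and $\Bbbk$ is algebraically closed. Hence, the group of points
of $Y$ over each completion of $F$ is $2$-divisible, and the Kummer class of $P$ in
\[
H^1(F,Y[2])=H^1(F,R[2])
\]
is everywhere locally trivial. The Tate--Shafarevich group of $R$ is the Brauer
group of a smooth projective rational surface over $\Bbbk$ (see
\cite[\S4]{Grothendieck}), which is zero. Thus, this class is also the Kummer class
of a point $Q\in E$. Over $\Bbbk(s)$, the Kummer class of $P+Q$ vanishes, that is,
$P+Q\in2\MW(Z)$.

The group $\MW(Z)$ is torsion free. Therefore, its subgroups $\MW(X)^\sigma$ and
$E$, being common eigenlattices of $\sigma$ and $\iota$, are primitive. This gives
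the injectivity and the uniqueness. Finally, the section $\frac12(P+Q)$ has even
height $\frac12(P^2+3Q^2)$, whence $P^2\equiv Q^2\bmod4$. The statement on products
follows by polarization.
\end{proof}

Recall that each class in $\mathbf E_8/2\mathbf E_8$ of square $2\bmod4$ contains
exactly two roots, which are opposite. Thus, if $P^2\equiv2\bmod4$, the vector $Q$
in Lemma~\ref{lem.descent} can be chosen to be a root. We call it a root
\emph{associated} with $P$; it is unique up to sign.

\begin{lemma}\label{lem.C0}
Let $P\in\MW(X)^\sigma$, $P^2\equiv2\bmod4$, and let $Q$ be an associated root.
Then the section $P':=\frac12(P+Q)$ of $Z$ projects isomorphically onto a smooth
rational bisection $C\subset X$ of trace $P$. This curve misses the singular
points of the fibers of $X$.
\end{lemma}

\begin{proof}
We have $P'+\iota P'=P$, and $P'-\iota P'=Q$ has height $12$ on $Z$. By
\eqref{eq.height}, $(P'.\iota P')=(Q.O)=2$. The pull-back of $C$ is the union of the
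two $(-4)$-curves $P'$ and $\iota P'$, so that $2(C.C)=-4-4+4$. Hence, $C$ is a
smooth rational curve. The covering $C\to\PP^1$ is ramified over $0$ and $\infty$
only, and the fibers over these points are smooth.
\end{proof}

\subsection{End of the proof}\label{proof.20}
Let $X\to\Pi$ be given by Theorem~\ref{th.K3}; such surfaces exist by
Proposition~\ref{prop.Lambda}. The two branch points of
$\Pi\to\Pi/\sigma\cong\PP^1_\Q$ form a Galois invariant set. Choose a function
$q\in\Q(\Pi)^\sigma$ that has odd order precisely at these two points of
$\Pi/\sigma$, and let $\Pi'\to\Pi$ be the double covering given by $\sqrt q$. The
base change of $X$ to $\Pi'$ is a model of $Z$ over $\Q$, and both $\sigma$ and
$\iota$ are defined over $\Q$. Hence, $\Gal(\bar\Q/\Q)$ acts on $E$ by isometries.
Replacing $q$ with $cq$, $c\in\Q^\times$, twists this action by the character of
$\Q(\sqrt c)$.

For $i=0,\ldots,5$, let $Q_i$ be a root associated with $\hat m_i$. The section
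$\hat m_i$ is defined over $\Q$. By the uniqueness in Lemma~\ref{lem.descent}, the
class $Q_i+2E$ is Galois invariant. Thus, the Galois group acts on $Q_i$ by a
character $\chi_i$ with values $\pm1$. By \eqref{eq.odd} and
Lemma~\ref{lem.descent}, the product $Q_1\cdot Q_i$ is odd, hence nonzero, for each
$i\ne1$. It follows that all characters $\chi_i$ are equal. We rescale $q$ to make
them trivial. Then
\begin{equation}\label{eq.rational}
\text{the sections $Q_i$ and $P_i':=\tfrac12(\hat m_i+Q_i)$, $0\le i\le5$, are
defined over $\Q$.}
\end{equation}
(For $P'_i$, recall that $\MW(Z)$ is torsion free.)

By Lemma~\ref{lem.descent}, the roots $Q_1,\ldots,Q_5$ are independent modulo $2E$.
They are $\iota$-skew-invariant, whereas $W^\rho$ is $\iota$-invariant. Therefore,
the rank of the generic fiber over $\Q(\Pi')$ is at least $15+5=20$.

It remains to show that the genus zero curve $\Pi'$ is $\PP^1_\Q$. The section
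$P_1'+\hat m_2$ is defined over $\Q$, and its height on $Z$ is $12+36+6=54$. By
\eqref{eq.height}, it cuts on $O\cong\Pi'$ a divisor of odd degree $23$. Hence,
$\Pi'\cong\PP^1_\Q$. The bounds on $\deg A$ and $\deg B$ express the fact that
$\chi(\OO_Z)=4$.
\qed

\subsection{Proof of Corollary~\ref{cor.count}}\label{proof.count}
We use Silverman's specialization theorem \cite[Theorem C]{Silverman}: for an
elliptic curve with nonconstant $j$-invariant over the function field of a curve
over $\Q$, the specialization homomorphism is injective at all but finitely many
rational points. There are $\gg H^{1/24}$ rational numbers $s$ with numerator and
denominator at most $cH^{1/48}$ in absolute value. If $c>0$ is small enough, the
corresponding fibers of the curve in Theorem~\ref{th.20} have height at most $H$.
All but finitely many of them have rank at least $20$, and each $j$-invariant
appears at most $48$ times.
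\qed

\section{Proof of Theorem~\ref{th.21}}\label{S.21}

\subsection{Rational bisections}
The next lemma is essentially \cite[Proposition 6]{Elkies:17}.

\begin{lemma}\label{lem.bisection}
Let $X$ be an elliptic $K3$-surface with irreducible fibers, and let $D$ be an
effective divisor of trace $w$ such that $(D.f)=2$ and $(D.D)<0$. Then either $D$
is a smooth rational curve, or the coset $w+2\MW(X)$ contains a vector of square
at most $(D.D)+8$.
\end{lemma}

\begin{proof}
The divisor $D$ consists of a horizontal part $D'$ and $k\ge0$ fibers, and
$(D'.D')=(D.D)-4k$. If $D'$ is an integral curve, then $(D'.D')\ge-2$; hence, $k=0$
and $D$ is a $(-2)$-curve. Otherwise, $D'$ consists of two sections $y,y'$,
possibly equal. Then $y-y'\in w+2\MW(X)$ and $(D'.D')=(y-y')^2-8$.
\end{proof}

A smooth rational bisection of trace $w$ has class
\[
D_w:=2o+\tfrac14(w^2+6)f+w.
\]
Conversely, this class has self-intersection $-2$ and is effective whenever
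$w^2\equiv2\bmod4$. One has
\begin{equation}\label{eq.DD}
(D_w.D_{w'})=\tfrac12(w-w')^2-2.
\end{equation}

Recall the vectors $v_0$, $v_1$, $v$, $\tilde v$ defined in \S\ref{s.vectors}. A
marked surface is called \emph{good} if
\begin{itemize}
\item $f$ and $o$ are the classes of a fiber and a section of an elliptic
fibration with irreducible fibers,
\item $D_{v_0}$ and $D_{v_1}$ are the classes of smooth rational curves $C_0$ and
$C_1$, and
\item $C_0$ misses the singular points of the fibers.
\end{itemize}
These conditions are Zariski open in families: on a good surface, the four line
bundles involved have no higher cohomology, so that their sections deform.

\begin{lemma}\label{lem.good}
There is a complex $K3$-surface $\tX$ with $\NS(\tX)=U\oplus\tW(-1)$. This surface,
marked by the inclusion $W\subset\tW$, is good. So is any surface with $\NS(X)=S$
and $f$ nef.
\end{lemma}

\begin{proof}
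The odd part of $\discr\tW$ is cyclic of order $273$. The $2$-part has order $4$.
The vector $c:=a_0+a_4+a_5$ is characteristic in $\tL$ and $c^2=10$. Hence,
$(0,\frac32c)$ is an element of order $2$ in $\discr\tW$ with nonintegral square,
and it splits off an orthogonal summand of order $2$. Therefore, the local
conditions in \cite[Theorem 1.12.2]{Nikulin} are vacuous, and $U\oplus\tW(-1)$
embeds primitively to the $K3$-lattice. The surface $\tX$ exists by the
surjectivity of the period map.

In both cases, by Lemma~\ref{lem.W} and the Torelli theorem, the fibers are
irreducible and $\sigma$ is induced by a symplectic automorphism. The curve $C_0$
is given by Lemma~\ref{lem.C0}, and $C_1$ is given by Lemmas~\ref{lem.bisection}
and~\ref{lem.v}(\ref{i.v.6}).
\end{proof}

\subsection{A line bundle on a curve of genus one}\label{s.bundle}
Let $X\to\Pi$ be a good surface. Denote by $p\mapsto\bar p$ the deck involutions of
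the coverings $C_i\to\Pi$, and let
\[
\Gamma':=C_0\times_\Pi C_1,\qquad
\Gamma:=\Gamma'/\bigl((p_0,p_1)\sim(\bar p_0,\bar p_1)\bigr).
\]
If $C_i$ is given by $z^2=q_i$, where $q_i$ is a square free binary quadratic form,
then $\phi\colon\Gamma\to\Pi$ is the double covering $z^2=q_0q_1$. Thus, $\Gamma$ is
a reduced connected curve of arithmetic genus one, with at worst nodes as
singularities, and $\phi_*\OO_\Gamma=\OO\oplus\OO(-2)$.

By Lemma~\ref{lem.v}(\ref{i.v.4}), we have $v^2\equiv0\bmod4$. Consider the class
\[
D:=2o+(\tfrac14v^2+1)f+v,\qquad (D.D)=-4.
\]
It has degree $2$ on the fibers, which are integral curves of arithmetic genus
one. Hence, it defines a double covering $\kappa\colon X\to\Sigma$ of the
$\PP^1$-bundle $\Sigma\to\Pi$ associated with the direct image of $\OO_X(D)$. On a
smooth fiber, $\kappa$ identifies $p$ with $v-p$. The tautological class $\delta$ on
$\Sigma$ has degree one on the fibers and satisfies
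\[
\kappa^*\delta=D,\qquad(\delta.\delta)=-2,\qquad H^0(\Sigma,\delta)=H^0(X,D).
\]

The smooth part of $X\to\Pi$ is a group scheme acting on $X$, and it contains $C_0$.
Thus, we have a morphism
\[
\gamma\colon\Gamma'\to X,\qquad(p_0,p_1)\mapsto p_0+p_1.
\]
Since $\bar p_0+\bar p_1=v-(p_0+p_1)$, the composition $\kappa\circ\gamma$ factors
through a morphism $g\colon\Gamma\to\Sigma$. Define
\[
\NN_X:=g^*\OO_\Sigma(\delta)\in\Pic\Gamma.
\]
Each step of this construction applies to families of good surfaces.

\begin{lemma}\label{lem.N}
The bundle $\NN_{\tX}$ is trivial. If $\NS(X)=S$, then $\NN_X$ is nontrivial.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem.v}(\ref{i.v.4}), the surface $\tX$ has two sections
$y_\pm:=\frac12(v\pm\tilde v)$. The sum of their classes is $D$; hence, their union
is the pull-back of a curve of class $\delta$. It suffices to show that
$\gamma(\Gamma')$ misses both sections. If $p_0+p_1$ lies on $y_\pm$, then $p_1$ is a
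common point of $C_1$ and the image of $C_0$ under the automorphism
$p\mapsto y_\pm-p$. This image is a smooth rational bisection of trace
$2y_\pm-v_0=v_1\pm\tilde v$. By \eqref{eq.DD}, its intersection number with $C_1$ is
$\frac12\tilde v^2-2=0$. Hence, the two $(-2)$-curves are disjoint.

Now, let $\NS(X)=S$. By Lemmas~\ref{lem.bisection} and~\ref{lem.v}(\ref{i.v.4}), the
class $D$ is not effective, and neither is $\delta$. The ruled surface $\Sigma$ is
$\F_e$ with $e$ even, and $\delta$ would be effective if $e\ge2$. Therefore,
$\Sigma=\Pi\times\PP^1$ and $\OO_\Sigma(\delta)=\OO(-1,1)$.

If $\NN_X$ is trivial, the second component of $g$ is given by two sections of
$\phi^*\OO(1)$. All sections of this bundle come from $\Pi$, so that $g$ factors
through $\phi$. Thus, $\kappa(p_0+p_1)=\kappa(\bar p_0+p_1)$ for a general point
$(p_0,p_1)\in\Gamma'$. This means that $\bar p_0+p_1$ equals $p_0+p_1$ or
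$\bar p_0+\bar p_1$. Both are impossible, as $\bar p_i\ne p_i$.
\end{proof}

\begin{proposition}\label{prop.nontorsion}
For all but finitely many points $\lambda\in\Lambda(\C)$ without CM, the bundle
$\NN_X$ of the corresponding surface has degree zero, and $\NN_X^{\otimes d}$ is
nontrivial for $1\le d\le12$.
\end{proposition}

\begin{proof}
The class $3f+o\in S$ is ample on $\tX$. As in \S\ref{s.marked}, include $\tX$ in a
family of marked surfaces over a smooth connected curve $V$ with a nonconstant
period map. Shrinking $V$, we can assume that all members are good. The curves
$\Gamma$ form a semistable curve over $V$. By Deligne's theorem
\cite[\S9.4, Theorem 1]{BLR}, its relative $\Pic^0$ is a smooth separated group scheme
$J\to V$, open in the relative Picard space. After shrinking $V$ once more, the
bundles $\NN_X$ define a section $\nu$ of $J$. By Lemma~\ref{lem.N}, this section
vanishes at $\tX$, but not identically.

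In characteristic zero, the kernel $J[d]$ is unramified over $V$. Since it is also
separated, its zero section is open and closed. If $d\nu=0$, the connectedness of $V$
would imply that $\nu=0$. Hence, each section $d\nu$, $d\ge1$, has finitely many zeros.

Finally, the image of $V$ in $\Lambda(\C)$ is cofinite, and two good surfaces
representing the same point are isomorphic by a map preserving $f$, $o$, $v_0$, and
$v_1$, as these classes are fixed by $\rho$.
\end{proof}

\subsection{End of the proof}\label{proof.21}
By Proposition~\ref{prop.Lambda}, we can choose a point $\lambda\in\Lambda(\Q)$
without CM for which the conclusion of Proposition~\ref{prop.nontorsion} holds. Let
$X\to\Pi$ be given by Theorem~\ref{th.K3}, and let $\Pi'$ be as in \S\ref{proof.20}.
The curves $C_0$, $C_1$, $\Gamma'$, $\Gamma$ and the bundle $\NN_X$ are defined over
$\Q$. Let, further, $C_0'\subset X$ be the bisection of trace $\hat m_1$ given by
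Lemma~\ref{lem.C0}. By \eqref{eq.rational}, the three coverings $C_0$, $C_0'$, and
$\Pi'$ of $\Pi$ are isomorphic over $\Q$.

By \eqref{eq.DD} and Lemma~\ref{lem.v}(\ref{i.v.odd}), the number $(C_0'.C_1)$ is
odd. Hence, as in \cite{Elkies:17},
\begin{equation}\label{eq.point}
\text{$\Gamma'\cong C_0'\times_\Pi C_1$ has a closed point of odd degree.}
\end{equation}
The branch points of $\Pi'\to\Pi$ are the fixed points of $\sigma$. They are not
rational, since the multipliers of $\sigma$ are $\omega^{\pm1}$. Thus, they form one
closed point of degree $2$, and $C_1\to\Pi$ is branched over either none or both of
them. In each case, we find a curve with infinitely many rational points over whose
function field the generic fiber of $X$ has rank at least $21$. Since $j$ is
nonconstant, the theorem will then follow from Silverman's specialization theorem
(see \S\ref{proof.count}).

\subsubsection{No common branch points}
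In this case, $\Gamma'\to\Gamma$ is an \'etale double covering of smooth geometrically
connected curves of genus one. The curve $\Gamma'$ has a rational divisor of degree
$4$. By \eqref{eq.point}, it has one of degree $1$ and, hence, a rational point. The
bundle $\NN_X$ is a rational point of $\Jac\Gamma$ that is not annihilated by any
positive integer $d\le12$. By Mazur's theorem~\cite{Mazur}, a torsion point of an
elliptic curve over $\Q$ has order at most $12$. Thus, $\Jac\Gamma$ has positive rank.
So does the isogenous curve $\Gamma'$, and $\Gamma'(\Q)$ is infinite.

Over $\Q(\Gamma')$, we have the $20$ independent points defined over $\Q(\Pi')$ and the
point $p_1-\bar p_1\ne0$. The base change of $X$ to $C_1$ has $\chi=4$ and at most two
reducible fibers, of type $\mathrm I_2$ or $\mathrm{IV}$. By the height
formula~\cite{Shioda}, its nonzero sections have height at least $8-\frac43$. Hence,
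$p_1-\bar p_1$ has infinite order. This point changes sign under the involution of
$\Gamma'$ over $\Pi'$, so it is independent of the other twenty.

\subsubsection{Two common branch points}
In this case, $C_1$ is given by $\sqrt{cq}$ for some $c\in\Q^\times$. The point in
\eqref{eq.point} has odd degree, and it does not lie over the branch locus. Hence, $c$
is a square in a number field of odd degree. Then $c$ is a square in $\Q$, and
$C_1\cong\Pi'$ over $\Pi$. We obtain a section $P'$ of $Z$, defined over $\Q$, such that
$P'+\iota P'=v_1$.

Suppose that $P'-\iota P'\in E\otimes\Q$. Then this section is $\sigma$-invariant.
Equivalently, $\sigma P'-P'$ is $\iota$-invariant, that is, it belongs to $W$. Hence,
\[
\sigma v_1-v_1=2(\sigma P'-P')\in2W,
\]
contradicting Lemma~\ref{lem.v}(\ref{i.v.odd}). Thus, the $\iota$-skew-invariant section
$P'-\iota P'$ is independent of $W^\rho$ and $Q_1,\ldots,Q_5$, and the rank over the
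function field of $\Pi'\cong\PP^1_\Q$ is already at least $21$.
\qed

\end{document}
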